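\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\pc}{pc}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Min}{Min}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{The isomorphism problem for special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm which decides whether the fundamental groups of two compact special cube complexes are isomorphic. It also decides whether an isomorphism can match prescribed tuples up to conjugacy, so Whitehead's problem is solvable in all such groups. No hyperbolicity, and no condition on flats, is assumed.

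The main step is a co-Hopf theorem for special groups. It reduces both problems to finitely many systems of equations in right-angled Artin groups.
\end{abstract}

\maketitle

\section{Introduction}

Sela \cite{SelaIso} solved the isomorphism problem for a large class of torsion-free hyperbolic groups by combining Makanin's algorithm with the theory of actions on $\mathbb R$-trees. In \cite{Groves}, Groves began to carry Sela's methods over to CAT$(0)$ groups with isolated flats. That line of work led to the solution of the isomorphism problem for toral relatively hyperbolic groups by Dahmani and Groves \cite{DGr}, and to further results of Dahmani and Guirardel \cite{DGu} and of Dahmani and Touikan \cite{DT}. All of these depend on relative hyperbolicity. For CAT$(0)$ groups in general the problem is open.

A central class of CAT$(0)$ groups whose flats need not be isolated was introduced by Haglund and Wise \cite{HW}. We call a group \emph{special} if it is the fundamental group of a compact cube complex which admits a local isometry to the Salvetti complex of a right-angled Artin group. Examples are the finite index subgroups of right-angled Artin groups, the commutator subgroups of right-angled Coxeter groups, and graph braid groups. Fioravanti has extended the Paulin construction and the shortening argument to special groups, and has proved that their outer automorphism groups are finitely generated \cite{F1,F2}.

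Beyond relative hyperbolicity, the isomorphism problem has been solved for several families defined by graphs: right-angled Artin groups \cite{Droms}, graph products \cite{EH} and Coxeter groups \cite{F3}. To our knowledge it has remained open even for finite index subgroups of right-angled Artin groups. Our main result is the following.

\medskip
\noindent{\bf Theorem \ref{Main}.}
{\sl There is an algorithm which, given finite presentations of two special groups, decides whether they are isomorphic.}
\medskip

Compactness of the cube complex matters here, since Bridson \cite{Bridson} showed that the isomorphism problem is unsolvable for finitely presented subgroups of right-angled Artin groups. The proof also gives a relative statement.

\medskip
\noindent{\bf Theorem \ref{Marked}.}
{\sl There is an algorithm which, given finite presentations of special groups $G$ and $H$ and finite tuples $\mathbf g_1,\dots,\mathbf g_p$ in $G$ and $\mathbf h_1,\dots,\mathbf h_p$ in $H$, decides whether some isomorphism $G\to H$ takes each $\mathbf g_j$ to a conjugate of $\mathbf h_j$.}
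\medskip

For $G=H$ this extends Whitehead's theorem on free groups, and Day's on right-angled Artin groups \cite{Day}, to all special groups.

One-ended torsion-free hyperbolic groups are co-Hopfian \cite{SelaGAFA}, so two of them are isomorphic as soon as each embeds in the other. We look for a criterion of the same kind. Injectivity is easy to enforce: as in Stallings \cite{Stallings}, an endomorphism of a special group is injective if it is bijective on one suitable finite quotient. Surjectivity is the real difficulty, since many special groups are far from co-Hopfian. We show that it can fail only at finitely many conjugacy classes of centralisers, which we call \emph{levels}, and there only in the way it fails for free products and for free abelian groups. An isomorphism can be normalised at all levels at once, in one of finitely many computable ways. The normalisations can be written as equations, and the theorem of Diekert and Muscholl \cite{DM} decides whether these have solutions.

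We use neither the Rips machine nor the shortening argument, but several ideas are borrowed. Levels, the order in which we treat them, and the automorphisms attached to them are close relatives of Fioravanti's hierarchy, twists and pseudo-twists \cite{F2}. The counting in Section \ref{CoHopfSection} is modelled on Delzant's \cite{Delzant}. Lemma \ref{Linear} uses the idea behind Bulitko's bound on exponents of periodicity (see \cite{KP}). Lemma \ref{CC} is a variant of the centraliser conditions of Minasyan \cite{Minasyan} and Toinet \cite{Toinet}.

The paper is arranged as follows. Section \ref{Prelim} collects known facts and introduces levels. In Section \ref{Dense} we show that one congruence condition on an endomorphism controls all centralisers. In Section \ref{Deform} we compute the ways in which a group can be deformed at a level, and use them to normalise isomorphisms. Section \ref{CoHopfSection} contains the main technical result, Theorem \ref{CoHopf}. The algorithms are given in Section \ref{Conclusion}.

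\section{Right-angled Artin groups and their special subgroups}\label{Prelim}

We write $Z_G(B)$ for the centraliser of $B$ in $G$, and $\ad(g)$ for $x\mapsto gxg^{-1}$. A subgroup is \emph{root-closed} if it contains $g$ whenever it contains some $g^n$ with $n\ge1$.

\subsection{Parabolic subgroups}

Let $A$ be the right-angled Artin group on a finite graph with vertex set $\Delta$. We identify $A$ with the vertex set of the universal cover of its Salvetti complex, and measure distance in the $1$-skeleton. For $v\in\Delta$, the hyperplanes labelled $v$ are the edges of a tree $T_v$. The edge stabilisers are the conjugates of $A_{\lk(v)}$. The natural maps $a\mapsto a_v$ from $A$ to $T_v$ satisfy $d(a,b)=\sum_vd(a_v,b_v)$. The cyclically reduced length $\|g\|$ of $g$ is the sum of its translation lengths on the $T_v$.

For $\Lambda\subseteq\Delta$ put $\Lambda^\perp=\bigcap_{v\in\Lambda}\lk(v)$. A \emph{parabolic} subgroup is one of the form $P=aA_\Lambda a^{-1}$, and then $P^\perp=aA_{\Lambda^\perp}a^{-1}$. It is \emph{irreducible} if $\Lambda$ is nonempty and does not span a join. Parabolic subgroups $P,P'$ are \emph{orthogonal} if $P'\le P^\perp$, which is a symmetric relation.

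The next facts are known. See \cite{AM} for (1), \cite[\S6]{MO} for (2) and \cite{Toinet} for the last sentence of (4). Part (3) follows from (2) and the centraliser theorem of Servatius \cite{Servatius}.

\begin{proposition}\label{Standard}\leavevmode
\begin{enumerate}
\item Parabolic subgroups are root-closed and closed under intersection, and a chain of them has at most $|\Delta|$ strict inclusions. The smallest parabolic subgroup $\pc(B)$ containing a subset $B$ is a direct product of pairwise orthogonal irreducible ones, the \emph{factors of $B$}. Each irreducible parabolic subgroup of $\pc(B)$ lies in a factor. The operation $\perp$ reverses inclusions. The normaliser of $P$ is $P\times P^\perp$; we write $\pi_P$ for its projection to $P$.
\item Every subgroup $B$ contains an element $g$ with $\pc(g)=\pc(B)$. If $g$ is cyclically reduced with support $\Lambda$ then $\pc(g)=A_\Lambda$.
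\item If a subgroup $B$ has factors $P_1,\dots,P_k$ then
\[Z_A(B)=Z_1\times\dots\times Z_k\times\pc(B)^\perp .\]
Here $Z_i$ is trivial if $\pi_{P_i}(B)$ is non-abelian. Otherwise $Z_i$ is a maximal cyclic subgroup of $P_i$ which contains $\pi_{P_i}(B)$.
\item The group $A$ is linear, bi-orderable and residually a finite $2$-group. Elements of $A$ which are conjugate in its pro-$2$ completion $\widehat A$ are conjugate in $A$.
\end{enumerate}
\end{proposition}

Thus in any subgroup of $A$, centralisers are root-closed and chains of centralisers have bounded length. In particular, no centraliser is conjugate to a proper subgroup of itself.

\begin{lemma}\label{Basic}\leavevmode
\begin{enumerate}
\item The normaliser of an abelian subgroup of $A$ centralises it.
\item If $B$ is non-abelian and $P=\pc(B)$ is irreducible, then $Z_A(B')=P^\perp$ for every nontrivial normal subgroup $B'$ of $B$.
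\item Let $Q$ be the quotient of $A$ by a fully invariant subgroup, possibly trivial, and let $Q_\Lambda$ be the image of $A_\Lambda$. Suppose that for each $v\in\Lambda$, some element of $Q_\Lambda$ conjugates $q$ into $Q_{\lk(v)}$. Then $q\in Q_{\Lambda^\perp}$.
\item Given $s_1,\dots,s_l\in A$, there is $a\in A$ for which all $d(a,s_ia)$ are bounded in terms of $|\Delta|$ and the numbers $\|s_i\|$, $\|s_is_j\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The projection of the normaliser to each factor normalises a cyclic group, and so centralises it by bi-orderability.

(2) Since $B$ normalises $\pc(B')$ and $P$ is irreducible, $\pc(B')=P$. By Proposition \ref{Standard}(3) the centre of $B$ is trivial, so $B'$ is non-abelian by (1). Now apply Proposition \ref{Standard}(3) to $B'$.

(3) The retractions $A\to A_\Theta$ descend to $Q$. Suppose that $q\in Q_\Theta$ and $q=psp^{-1}$, with $p\in Q_\Lambda$ and $s\in Q_{\Theta'}$. Retracting to $Q_\Theta$ shows that $q$ is $Q_\Lambda$-conjugate into $Q_{\Theta\cap\Theta'}$. By induction the given $q$ is $Q_\Lambda$-conjugate into $Q_{\Lambda^\perp}$, which $Q_\Lambda$ centralises.

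(4) The set $\Min(s)=\{a: d(a,sa)=\|s\|\}$ consists of those $a$ such that every $a_v$ lies in the axis or fixed set of $s$ in $T_v$. So it is convex. It maps onto each of these subtrees, because it meets every $s$-invariant convex subcomplex, including both sides of the carrier of an $s$-invariant hyperplane. The distance between the subtrees for $s$ and $s'$ is at most the translation length of $ss'$. Counting separating hyperplanes gives $d(\Min(s),\Min(s'))\le\|ss'\|$. Now apply the Helly property to cubical neighbourhoods of the sets $\Min(s_i)$.
\end{proof}

\subsection{Special subgroups and equations}

A subgroup $G\le A$ is \emph{special} if it acts cocompactly on a nonempty convex subcomplex $Y$. The special groups are exactly the groups isomorphic to such subgroups. Given a presentation of a special group, or generators of a special subgroup, one can find $Y/G$ and its local isometry to a Salvetti complex by enumeration. We fix $G$ and $Y$, and let $\nu$ be the number of vertices of $Y/G$.

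\begin{lemma}\label{Cocompact}
If $B\le G$ then $\pc(B)=yA_\Lambda y^{-1}$ for some vertex $y$ of $Y$. For any vertex $y$ of $Y$ and any $P=yA_\Lambda y^{-1}$, the group $G\cap P$ acts on $Y\cap yA_\Lambda$ with at most $\nu$ orbits of vertices. If $P$ is a product of pairwise orthogonal parabolic subgroups $P_i$, then $\prod(G\cap P_i)$ has index at most $\nu^{|\Delta|}$ in $G\cap P$.
\end{lemma}

\begin{proof}
Take $g\in B$ with $\pc(g)=\pc(B)$, and $y\in Y\cap\Min(g)$. This proves the first claim. An element of $G$ which takes one vertex of $yA_\Lambda$ to another lies in $P$, which gives the second. The third follows, because a convex subcomplex of a product is a product.
\end{proof}

Call $L\subseteq A$ \emph{regular} if the geodesic words representing elements of $L$ form a regular language. (In \cite{DM} these sets are called normalized regular.)

\begin{theorem}[Diekert and Muscholl \cite{DM}]\label{DM}
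There is an algorithm which, given $A$, a finite system of equations and inequations with coefficients in $A$, and regular sets in which the variables must lie, decides whether there is a solution.
\end{theorem}

Regular sets are closed under Boolean operations. Each $A_\Lambda$ is regular, as is the set of cyclically reduced elements with a given support. If $1\in Y$ then $G$ is regular, since a geodesic word represents an element of $G$ exactly when it labels a based loop in $Y/G$. So, with extra variables, we may require that an element lies in, or avoids, a coset of any special subgroup. This includes the finite index subgroups of $G$.

\subsection{Domains and levels}

A \emph{domain} of $G$ is an irreducible parabolic subgroup $D$ with $D=\pc(G_D)$, where $G_D=G\cap D$. By Lemma \ref{Cocompact}, the factors of any subgroup of $G$ are domains, and there are finitely many $G$-conjugacy classes of domains. The group $G_D$ is either non-abelian or infinite cyclic, and in the second case we call $D$ \emph{cyclic}.

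A domain $D$ is \emph{saturated} if no strictly larger domain $D'$ has $G\cap D'^\perp=G\cap D^\perp$.

\begin{lemma}\label{Saturation}
For a domain $D$, let $D^+$ be the factor of $B=Z_G(G\cap D^\perp)$ which contains $D$. Then $D^+$ is the largest domain containing $D$ with $G\cap(D^+)^\perp=G\cap D^\perp$, so it is saturated. If $D$ and $E$ are orthogonal domains then so are $D^+$ and $E^+$.
\end{lemma}

\begin{proof}
If $\pi_{D^+}(B)$ is abelian then it is cyclic, and $D^+=D$. Otherwise $G\cap D^\perp\le Z_A(B)\le(D^+)^\perp$. Any domain $D'\ge D$ with $G\cap D'^\perp=G\cap D^\perp$ has $G_{D'}\le B$, so lies in $D^+$. Finally, $G_E\le G\cap D^\perp\le(D^+)^\perp$, so $E$ is orthogonal to $D^+$. Repeating this argument replaces $E$ by $E^+$.
\end{proof}

\begin{definition}
A \emph{level} of $G$ is a subgroup $C_D=Z_G(G_D)$, where $D$ is a saturated domain. We put $V_D=Z_G(C_D)$. The level is \emph{abelian} if $V_D$ is abelian, and \emph{non-abelian} otherwise.
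\end{definition}

\begin{lemma}\label{Level}
Let $D$ be saturated, and put $C=C_D$, $V=V_D$ and $N=G\cap(D\times D^\perp)$.
\begin{enumerate}
\item $D$ is a factor of $V$. Every other factor $E$ is saturated and cyclic, with $N\le C_E$. Also $V=G\cap\pc(V)$, and $N$ is the normaliser of $C$ in $G$.
\item If $D$ is not cyclic then $C=G\cap D^\perp=Z_G([V,V])$.
\item If $D$ is cyclic then $V$ is abelian and $C=N$. Moreover $Z_G(C')=V$ whenever $C'\trianglelefteq C$ and $C/C'$ is cyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $G_D\le V\le Z_G(G\cap D^\perp)$ and $D=D^+$, the domain $D$ is a factor of $V$. If $E$ is another factor then $E^+$ is orthogonal to $D$, so $G_{E^+}\le C\le Z_A(V)$. By Proposition \ref{Standard}(3), $E^+=E$ is cyclic and $Z_A(V)$ centralises $G_E$. Hence $G_E\le V$, and $C_E$ contains the finite index subgroup $G_DC$ of $N$. Since centralisers are root-closed, $N\le C_E$ and $V=G\cap\pc(V)$. The group $N$ normalises $G_D$, hence $C$. Conversely the normaliser of $C$ normalises $\pc(V)$, so lies in $N$.

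(2) By (1), $[V,V]$ is a nontrivial normal subgroup of $\pi_D(V)$. Apply Lemma \ref{Basic}(2).

(3) Only the last claim needs proof. The group $B=Z_G(C')$ contains $V$ and is normalised by $C$. If $B$ is abelian then $B=V$ by Lemma \ref{Basic}(1). Otherwise $\pi_F(B)$ is non-abelian for some factor $F$ of $B$. Then $C'\le F^\perp$ and $C\le F\times F^\perp$, so $\pi_F(C)$ is cyclic. Thus $G_F\not\le C$, so $F$ is not orthogonal to $D$, and therefore $D<F$. Now $\pi_F(G\cap D^\perp)$ lies both in $D^\perp$ and in the cyclic group $\pi_F(C)\ge G_D$, so it is trivial. Hence $G\cap D^\perp=G\cap F^\perp$, contradicting saturation.
\end{proof}

Given a level $C$, the letters $D,V,N$ will always have the above meaning. Let $V_0$ be the intersection of $G$ with the product of those factors $E$ of $V$ for which $C_E\ne C$.

If $C$ is non-abelian then $V_0=V\cap C$. We call $U=N/C$ the \emph{top} of the level and identify it with $\pi_D(N)$. After conjugating $G$ in $A$ we may assume that $1\in Y$ and $D=A_\Lambda$, and we do so whenever we work at one level. Then $U$ acts freely and cocompactly on $Y_D=Y\cap D$, and $G_D$ is normal of finite index in $U$.

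If $C$ is abelian, its \emph{top} is the free abelian group $M=V/V_0$, which is nontrivial. Every element of $V\smallsetminus V_0$ has centraliser $C$. So the elements of $V$ with a larger centraliser generate a finite index subgroup of $V_0$.

\begin{lemma}\label{Canonical}
An isomorphism $\varphi\colon G\to H$ between special subgroups of right-angled Artin groups takes levels to levels. It takes the associated groups $V,V_0,N$ to their counterparts.
\end{lemma}

\begin{proof}
We have described $V,V_0,N$ algebraically in terms of $C$, so it suffices to show that $C'=\varphi(C)$ is a level. Put $V'=\varphi(V)$.

Suppose that $C$ is non-abelian. If $F$ is a factor of $V'$ with $\pi_F(V')$ non-abelian, then $C'\le F^\perp$, so $H_F$ is a non-abelian normal subgroup of $V'$. By Lemma \ref{Basic}(2), no two non-abelian normal subgroups of $V$ commute. So there is exactly one such $F$, and $C'=Z_H([V',V'])=H\cap F^\perp$. As $F$ is a factor of $Z_H(C')$, it is saturated, and $C'=C_F$.

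Suppose that $C$ is abelian, and let $E$ be a factor of $V'$. Then $C'/(C'\cap E^\perp)$ is cyclic, so $H_{E^+}\le Z_H(C'\cap E^\perp)=V'$ by Lemma \ref{Level}(3). Hence $E$ is saturated and cyclic, and $C'\le C_E$. The elements of $V'$ whose centraliser is larger than $C'$ generate a subgroup of infinite index, so $C'=C_E$ for some $E$.
\end{proof}

All this data can be computed. Every domain is conjugate to one of finitely many groups $yA_\Lambda y^{-1}$, and generators of $G\cap yA_\Lambda y^{-1}$ can be read from $Y/G$. Theorem \ref{DM} decides which of these groups are domains, which are saturated, and when one level is conjugate into another. It also recognises $\pc(V)$ in an enumeration of the groups $yA_\Lambda y^{-1}$ with $y\in Y$.

\section{Dense endomorphisms}\label{Dense}

By \cite[\S6]{HW} there are a finite index subgroup $A'$ of $A$ containing $G$ and a retraction $\rho\colon A'\to G$. These can be found by enumeration. Fix $m\ge[A:A']$. When two special groups are in play, take $m$ large enough for both.

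For a finitely generated group $\Gamma$, let $\Gamma^{(0)}$ be the intersection of the kernels of all homomorphisms from $\Gamma$ to the symmetric group of degree $m$. Let $\Gamma^{(j+1)}$ be generated by the squares in $\Gamma^{(j)}$. These subgroups have finite index and are respected by all homomorphisms. Put $\widetilde\Gamma=\varprojlim\Gamma/\Gamma^{(j)}$. There are continuous maps $\widetilde G\to\widetilde A\to\widehat A$, so $G$ embeds in $\widetilde G$.

For $B\le A$, let $\cl(B)\le A$ be the closure of $B$ in the pro-$2$ topology. Centralisers are closed, and so are parabolic subgroups, being retracts. An abelian subgroup $B$ has finite index in $\cl(B)$. Indeed, $B$ lies in the closed subgroup $\pc(B)\cap Z_A(B)=\prod Z_i\cong\Z^k$, whose closure in $\widehat A$ is $\Z_2^k$.

\begin{definition}
A homomorphism $G\to H$ is \emph{dense} if it induces an isomorphism $G/G^{(1)}\to H/H^{(1)}$.
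\end{definition}

\begin{lemma}\label{Injective}
A dense endomorphism $\theta$ of $G$ extends to an automorphism of $\widetilde G$, so it is injective. If $\theta$ maps a closed subgroup of $\widetilde G$ into itself then it maps it onto itself. If $P$ is parabolic and $\theta(G\cap P)\le P$, then $\theta^{-1}(P)=G\cap P$.
\end{lemma}

\begin{proof}
The map $\theta$ is bijective on $G/G^{(0)}$ and on $G^{(0)}/G^{(1)}$, which is the Frattini quotient of the $2$-group $G^{(0)}/G^{(j)}$. So it is bijective on every $G/G^{(j)}$. The first two claims follow. For the third, apply the second to the closure of $G\cap P$.
\end{proof}

\begin{lemma}\label{CC}
Let $e$ be the odd part of $|A/A^{(0)}|$. If $x\in\widetilde A$ centralises a subgroup $B$ of $A$, then $x^e$ lies in the closure of $Z_A(B)$ in $\widetilde A$.
\end{lemma}

\begin{proof}
After conjugating, choose a cyclically reduced $g\in B$ with $\pc(g)=\pc(B)=A_\Lambda$. We first show that $x$ lies in the closure of $Z_A(g)$. Let $q$ be the image of $x$ in $Q=A/A^{(j)}$. Replacing $g$ by a power, assume that $g\in A^{(j)}$.

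Let $A^*$ be the right-angled Artin group with generators $(v,pQ_{\lk(v)})$, for $v\in\Delta$ and $p\in Q$, in which $(v,pQ_{\lk(v)})$ commutes with $(w,pQ_{\lk(w)})$ when $v$ and $w$ are adjacent. Forgetting the second coordinate projects $A^*$ to $A$. The formula $v\mapsto((v,Q_{\lk(v)}),\bar v)$ defines a homomorphism $\iota\colon A\to A^*\rtimes Q$, which extends continuously to $\widetilde A\to\widehat{A^*}\rtimes Q$.

The element $\gamma=\iota(g)\in A^*$ is cyclically reduced. As $x$ commutes with $g$, the elements $\gamma$ and $q\cdot\gamma$ are conjugate in $\widehat{A^*}$, hence in $A^*$. So they differ by a sequence of cyclic permutations, and $q\cdot\gamma=u^{-1}\gamma u$ for some prefix $u$ of a power of $\gamma$. The projection $w$ of $u$ is a prefix of a power of $g$, it commutes with $g$, and $\iota(w)=(u,\bar w)$. Hence $\bar w\cdot\gamma=u^{-1}\gamma u$, and $q'=\bar w^{-1}q$ fixes $\gamma$.

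Distinct generators with the same first coordinate do not commute, so $q'$ fixes every letter of $\gamma$. Lemma \ref{Basic}(3) now gives $q'\in Q_{\Lambda^\perp}$. So $q$ lies in the image of $Z_A(g)$, as we wanted.

Write $Z_A(g)=\prod\langle c_i\rangle\times A_{\Lambda^\perp}$, and correspondingly $x=x_1\cdots x_kx_\perp$. Suppose that the projection of $B$ to its $i$th factor contains an element $b$ which does not commute with $c_i$. Retracting to that factor shows that $b$ commutes with $x_i$. The closure of $\langle c_i^e\rangle$ is isomorphic to $\Z_2$ and contains $x_i^e$. If $x_i^e\neq1$ then the closure of $\langle x_i^e\rangle$ contains a nontrivial power of $c_i$, which is impossible. So $x_i^e=1$ for all such $i$, and Proposition \ref{Standard}(3) finishes the proof.
\end{proof}

\begin{proposition}\label{Centralisers}
If $\theta$ is a dense endomorphism of $G$ and $B\le G$, then
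\[Z_G(\theta(B))\le\cl\big(\theta(Z_G(B))\big).\]
\end{proposition}

\begin{proof}
Let $z\in Z_G(\theta(B))$. Then $\theta^{-1}(z)\in\widetilde G$ centralises $B$. Let $x$ be its image in $\widetilde A$. Since $A^{(0)}\le A'$, the closure of $A'$ in $\widetilde A$ is open. So $x^e$ lies in the closure of $Z_A(B)\cap A'$, by Lemma \ref{CC}. The map $\theta\rho$ extends continuously from the closure of $A'$ to $\widehat A$. It sends $x$ to $z$, and $Z_A(B)\cap A'$ into $\theta(Z_G(B))$. Hence $z^e\in\cl(\theta(Z_G(B)))$. As $e$ is odd, $z\in\cl(\langle z^e\rangle)$.
\end{proof}

\section{Deformations at a level}\label{Deform}

\subsection{Rigid elements}

Fix a level $C$. In this section $\Pi$ denotes a finitely generated group which is free if the level is non-abelian, and free abelian if it is abelian. Put
\[N[\Pi]=N*_C(C\times\Pi),\qquad G[\Pi]=G*_C(C\times\Pi)=G*_NN[\Pi].\]
Let $r\colon G[\Pi]\to G$ be the retraction which kills $\Pi$. When $\Pi=\langle t\rangle$ we write $G[t]$. In that case $\ker r$ is free on the letters $t_{gC}=gtg^{-1}$, for $gC\in G/C$. An element or subgroup of $G[\Pi]$ is \emph{elliptic} if it is conjugate into $G$.

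\begin{definition}\label{DefDeform}
A \emph{deformation} at $C$ is a homomorphism $\sigma\colon G\to G[\Pi]$ with $r\sigma=\mathrm{id}$ and $\sigma(N)\le N[\Pi]$. If the level is non-abelian we also require that $\sigma$ is the identity on $C$. An element $n\in N$ is \emph{rigid} if $\sigma(n)$ is elliptic for every deformation $\sigma$.
\end{definition}

At a non-abelian level, $N[\Pi]/C=U*\Pi$, and $\sigma$ induces $\bar\sigma\colon U\to U*\Pi$. The element $\sigma(n)$ is elliptic exactly when $\bar\sigma(nC)$ is conjugate into $U$, so we may speak of rigid elements of $U$. At an abelian level, $\sigma(n)=n\chi(n)$ for a homomorphism $\chi\colon N\to\Pi$, and $\sigma(n)$ is elliptic exactly when $\chi(n)=1$. In both cases isomorphisms preserve rigidity.

\begin{lemma}\label{Combine}
Given deformations $\sigma$ and $\sigma'$, there is a deformation $\sigma''$ such that $\sigma(B)$ and $\sigma'(B)$ are elliptic whenever $\sigma''(B)$ is.
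\end{lemma}

\begin{proof}
Let $\Pi''$ be $\Pi*\Pi'$ or $\Pi\times\Pi'$, according to the kind of level. In $G[\Pi'']$ the group $\Pi$ commutes with $\sigma'(C)$. So $\sigma'$ extends to a map $G[\Pi]\to G[\Pi'']$ which is the identity on $\Pi$. Let $\sigma''$ be $\sigma$ followed by this map. Killing $\Pi'$ recovers $\sigma$, and killing $\Pi$ recovers $\sigma'$.
\end{proof}

\begin{lemma}\label{Decide}
It is decidable whether an element $n\in N$ is rigid.
\end{lemma}

\begin{proof}
A \emph{weak deformation} is a homomorphism $\sigma\colon G\to G[t]$ such that $r\sigma$ is dense, $\sigma(N)\le N[t]$ and, at a non-abelian level, $\sigma(C)\le C$. We claim that $n$ fails to be rigid exactly when $\sigma(n)$ is non-elliptic for some weak deformation.

Suppose that $\sigma(n)$ is non-elliptic for a deformation $\sigma$. It is enough to reduce $\Pi$ to $\langle t\rangle$. At an abelian level, use a homomorphism $\Pi\to\langle t\rangle$ which does not kill $\chi(n)$. At a non-abelian level, send the basis elements $t_i$ to $u_itu_i^{-1}$, with $u_i\in G_D$. Since $G_D$ is infinite, we can arrange that $u_i^{-1}au_j\neq1$ whenever $i\ne j$ and $t_i^{\pm1}at_j^{\pm1}$, with $a\in U$, occurs in the cyclically reduced form of $\bar\sigma(nC)$. Then no letter $t$ cancels.

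Conversely, let $\sigma$ be a weak deformation, and write $\sigma(g)=\omega(g)\theta(g)$ with $\theta=r\sigma$. By Lemma \ref{Injective}, $\theta^{-1}(C)=C$ and $\theta^{-1}(N)=N$. Let $G$ act on the letters through $\theta$. The letters occurring in $\omega(N)$ are indexed by $N/C$, each has stabiliser $C$, and they lie in finitely many orbits, say $k$. If two of them are in one $G$-orbit then they are in one $N$-orbit. Deleting the letters of all other orbits from $\omega$ therefore gives a cocycle $\omega'$ for which $g\mapsto\omega'(g)g$ is a deformation, with $\Pi$ of rank $k$. (At an abelian level, $k\le1$.) If $\omega'(n)n$ is elliptic then $\omega(n)=\omega'(n)$ has the form $y(n\cdot y)^{-1}$, so $\sigma(n)$ is elliptic. This proves the claim.

Now $C=G\cap A_\Theta$, where $A_\Theta$ is $D^\perp$ or $D\times D^\perp$. Add to $A$ a generator $t$ commuting with $\Theta$. Attach to $Y/G$ the product of a circle with the subcomplex $(Y\cap A_\Theta)/C$. The result maps by a local isometry to the new Salvetti complex, so $G[t]$ is a special subgroup of the new group. So is $N[t]$, in the same way. An element of $G[t]$ is non-elliptic exactly when its cyclic reduction involves $t$. Density of $r\sigma$ depends only on the images of the generators modulo a finite index subgroup. So Theorem \ref{DM} decides whether the required weak deformation exists.
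\end{proof}

\subsection{Twists}

\begin{lemma}\label{Extend}
Let $\sigma$ be a deformation, let $G\le G'$, and let $\alpha\colon N\to G'$ be a homomorphism. Suppose that whenever $B\le N$ and $\sigma(B)$ is elliptic, $\alpha$ agrees on $B$ with some $\ad(h_B)$. Then $\alpha$ extends to $G$ so as to be a conjugation on every $B\le G$ with $\sigma(B)$ elliptic. Moreover:
\begin{enumerate}
\item if $\alpha$ is an automorphism of $N$ and all $h_B$ lie in $N$, the extension is an automorphism of $G$;
\item if $G'=G[\Pi']$, $r\alpha=\mathrm{id}$ and all $r(h_B)$ are trivial, the extension is a section of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ act through $\sigma$ on the Bass--Serre tree of $G*_NN[\Pi]$. Applying $r$ shows that the vertex $N[\Pi]$ has stabiliser $N$. The quotient graph of groups is bipartite, and $\sigma(B)$ is elliptic exactly when $B$ fixes a vertex of the other kind. Let $e$ be an edge of the quotient leaving the vertex of $N$, with group $B$. In the path group, send each such $e$ to $h_Be$, apply $\alpha$ to $N$, and fix all other vertex groups and edges. This respects the relations and gives the extension. In case (1), the inverse comes from $\alpha^{-1}$ and the elements $\alpha^{-1}(h_B)^{-1}$. Case (2) is clear.
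\end{proof}

An automorphism obtained as in (1), and preserving $C$, is called a \emph{twist} at $C$.

\begin{lemma}\label{Independent}
Let $\alpha$ be a twist at $C$, and let $C_1$ be a level which is not conjugate into $C$. After composing with an inner automorphism, $\alpha$ preserves $C_1$ and induces the identity on its top.
\end{lemma}

\begin{proof}
Put $V_1=Z_G(C_1)$. Let $B=V_1$ if this is abelian, and $B=[V_1,V_1]$ otherwise. Then $Z_G(B)=C_1$, and the normaliser of $C_1$ acts on $B$ with kernel $C_1$. So it suffices to show that $\alpha$ is a conjugation on $B$.

Let $G$ act, through the deformation $\sigma$ which defines $\alpha$, on the tree of $G*_C(C\times\Pi)$. Applying $r$ shows that the stabilisers of edges, and of vertices of type $C\times\Pi$, are conjugate into $C$.

Suppose that $\sigma(b)$ is non-elliptic for some $b\in B$. If $b$ fixes a vertex, then this vertex is unique and has type $C\times\Pi$. It is then fixed by $C_1$, contrary to hypothesis. So $b$ has an axis, on which $C_1$ acts by translations. The kernel $C'$ of this action is conjugate into $C$, so $C'\ne C_1$. If $V_1$ is abelian then $C_1=Z_G(Z_G(C'))$ by Lemma \ref{Level}(3). This is conjugate into the centraliser $C$, a contradiction. If $V_1$ is non-abelian, it commutes with a hyperbolic element of $C_1$, so it acts on a line by translations. Then $b\in[V_1,V_1]$ has no axis, which is again a contradiction.

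Hence every finitely generated subgroup of $\sigma(B)$ is elliptic, and $\alpha$ is a conjugation on every finitely generated subgroup of $B$. One of these subgroups has the same centraliser as $B$. A conjugating element for it works on all of $B$.
\end{proof}

\subsection{Non-abelian levels}

A \emph{marking} of a non-abelian level is an ordered decomposition
\[U=U_1*\dots*U_k*\langle x_1\rangle*\dots*\langle x_l\rangle\]
with all $U_i$ and $x_j$ nontrivial, such that the nontrivial rigid elements are exactly the nontrivial elements conjugate into some $U_i$. The elements $x_j$ are part of the data.

\begin{proposition}\label{Markings}
Let $C$ be a non-abelian level.
\begin{enumerate}
\item A marking exists and can be computed. In any marking, each $U_i$ acts cocompactly on a convex subcomplex of $Y_D$.
\item One can compute a finite set of markings such that every marking is carried into this set by a twist at $C$.
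\end{enumerate}
\end{proposition}

\begin{proof}
(1) For any deformation $\sigma$, apply the Kurosh theorem to $\bar\sigma(U)\le U*\Pi$. This gives a decomposition of $U$ in which the $U_i$ represent the nontrivial maximal subgroups with elliptic image. If some element of some $U_i$ is not rigid, Lemma \ref{Combine} gives a refinement in which $(k+l,l)$ is lexicographically larger. By Grushko's theorem this process stops. We obtain a marking, and a deformation $\sigma$ under which only rigid elements of $N$ have elliptic image.

Let $\Pi'$ be free on $t_1,\dots,t_k,t_1',\dots,t_l'$. Define $U\to U*\Pi'$ by
\begin{equation}\label{Explicit}
u\mapsto t_iut_i^{-1}\quad(u\in U_i),\qquad x_j\mapsto t_j'x_j .
\end{equation}
The group $N[\Pi']$ may be identified with $\{(w,c)\in(U*\Pi')\times D^\perp: r(w)c\in N\}$. So \eqref{Explicit} lifts to a section $N\to N[\Pi']$, and by Lemma \ref{Extend}(2) it is induced by a deformation. Conversely, if \eqref{Explicit} is induced by a deformation then every nontrivial rigid element is conjugate into some $U_i$.

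To find a marking, enumerate decompositions of $U$ together with deformations inducing \eqref{Explicit}. Stop when the generators of each $U_i$, and their pairwise products, are rigid. This is decidable by Lemma \ref{Decide}, and by Serre's lemma it implies that all of $U_i$ is rigid.

A free factor of $U$ is a Morse subgroup, so its orbits in the $1$-skeleton of $Y_D$ are quasiconvex. A subgroup with quasiconvex orbits in a uniformly locally finite CAT$(0)$ cube complex acts cocompactly on a convex subcomplex \cite{Haglund}.

(2) Up to the order of the first $k$ factors, any other marking has the form $(g_iU_ig_i^{-1};y_j)$ for a tuple $(g_1,\dots,g_k;y_1,\dots,y_l)$ in $U$. By the theorem of Fouxe-Rabinovitch \cite{FR}, these tuples are those obtained from $(1,\dots,1;x_1,\dots,x_l)$ by the following moves: multiply $g_i$ on the right by an element of $U_i$; multiply $g_i$ on the left, or $y_j$ on either side, by an element of another current factor; invert or permute the $y_j$. Generators suffice as multipliers, and the moves descend to the finite set $(U/G_D)^{k+l}$. So we can compute one tuple for each residue class which occurs. Our finite set consists of the resulting markings, in all orders.

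Suppose that two tuples agree modulo $G_D$. The automorphism $\bar\alpha$ of $U$ taking one to the other is trivial on $U/G_D$. On each of the first $k$ factors it is conjugation by an element of $G_D$. Therefore $\bar\alpha\times\mathrm{id}$ preserves $N\le U\times D^\perp$, and by Lemma \ref{Extend}(1) it extends to a twist.
\end{proof}

\subsection{Abelian levels}

Let $C$ be an abelian level, and let $R$ be the group of rigid elements of $V$. By Lemma \ref{Combine} some deformation has $V\cap\ker\chi=R$, and by Lemma \ref{Decide} we can find one by enumeration. In particular $V/R$ is torsion-free. If $\chi(a)\neq1$ then the centraliser of $\sigma(a)$ lies in $C\times\Pi$, so $Z_G(a)\le C$. Hence $V_0\le R$.

\begin{lemma}\label{Congruence}
There is a computable $q\geq1$ such that every automorphism of $M$ which fixes $R/V_0$ pointwise and is the identity modulo $q$ is induced by a twist at $C$.
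\end{lemma}

\begin{proof}
As $\chi$ embeds $V/R$ in $\Pi$, there is $\mu\colon\Pi\to V/R$ such that $\mu\chi$ induces multiplication by some $q\ge1$ on $V/R$. An automorphism as in the statement has the form $\mathrm{id}+qf$, where $f$ factors through $V/R$. Lift $f$ to $\tilde f\colon V/R\to V$. Then $n\mapsto n\cdot\tilde f\mu\chi(n)$ is an endomorphism of $N$. It induces the identity on $V_0$ and on $N/V$, and $\mathrm{id}+qf$ on $M$, so it is an automorphism. It fixes $\ker\chi$ pointwise, so Lemma \ref{Extend}(1) applies.
\end{proof}

We shall twice construct deformations in the following way. Choose a finite symmetric generating set $\Sigma\ni1$ of $G$, containing any prescribed finite set, with defining relations of the form $s_1s_2s_3=1$. Let $G$ act on a tree through a homomorphism $\varphi$, and let $o$ be a vertex. Each relation gives a \emph{relation tripod}, spanned by $o$, $\varphi(s_1)o$ and $\varphi(s_1s_2)o$. Suppose that $\omega(p,p')\in\ker r\le G[t]$ is a $G$-equivariant function of pairs of vertices with $\omega(p',p)=\omega(p,p')^{-1}$. Suppose also that
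\begin{equation}\label{Additive}
\omega(p,p')=\omega(p,c)\,\omega(c,p')
\end{equation}
whenever $[p,p']$ is a side of a relation tripod with centre $c$. Then $s\mapsto\omega(o,\varphi(s)o)\,s$ respects the relations, so it defines a section $G\to G[t]$.

\begin{lemma}\label{Linear}
Let $a\in R$, and let $E$ be a saturated cyclic domain of a special group $H$. There is a computable finite set which contains $\pi_E(\varphi(a))$ for every isomorphism $\varphi\colon G\to H$ with $\varphi(C)=C_E$.
\end{lemma}

\begin{proof}
Here $A$ and $\Delta$ refer to $H$. Let $z$ generate $H_E$, and let $v$ occur in its cyclic reduction. Then $z$ translates along an axis $\lambda_0\subseteq T_v$, by a distance $\tau$.

For $p\in\lambda_0$, the pointwise stabilisers $P_j$ of $[p,z^jp]$ are parabolic, and $P_{j+1}=P_j\cap zP_jz^{-1}$. So for some $j\le|\Delta|$ the group $P=P_j$ is normalised by $z$. Then $P$ fixes $\lambda_0$ pointwise and is orthogonal to $E$. If $h\lambda_0$ meets $\lambda_0$ in length more than $b=(|\Delta|+2)\tau$, it follows that $hzh^{-1}\in z^{\pm1}P$. As $hzh^{-1}$ has only one factor, $h$ normalises $\langle z\rangle$ and so centralises it. Thus the $H$-translates of $\lambda_0$ correspond, through $\varphi$, to the cosets in $G/C$. They are invariantly oriented, and any two overlap in length at most $b$.

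Let $n_\lambda(p,p')$ be the signed length of $[p,p']\cap\lambda$. Given an odd function $f\colon\Z\to\Z$ which vanishes on $[-2b,2b]$, put
\[\omega(p,p')=\prod_\lambda t_\lambda^{f(n_\lambda(p,p'))},\]
where the translates $\lambda$ are taken in their order along $[p,p']$. Let $o\in\lambda_0$, and let $\Sigma$ contain $a$ and generators of $C$. On each side of a relation tripod, at most two lines pass through the centre and meet the side in length more than $2b$. So \eqref{Additive} holds provided that $f$ satisfies at most six equations $f(n+n')=f(n)+f(n')$ for each relation. In that case we get a deformation with $\chi(a)=t^{f(n_0)}$, where $n_0=n_{\lambda_0}(o,\varphi(a)o)$. Since $a$ is rigid, $f(n_0)=0$.

Regard the values of $f$ at $n_0$ and at the integers in these equations as unknowns; elsewhere we may take $f=0$. We have shown that the equations, together with oddness and the conditions $f(n)=0$ for $|n|\le2b$, imply $f(n_0)=0$. So $f(n_0)$ is a rational combination of the corresponding linear forms. The size of the system and its coefficients are bounded independently of $\varphi$, so Cramer's rule gives a computable bound for the coefficients of the combination. Evaluating at $f(n)=n$ bounds $|n_0|$. Finally, $n_0$ determines $\pi_E(\varphi(a))$.
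\end{proof}

\subsection{Patterns}

\begin{definition}
Let $C$ and $C'$ be levels of $G$ and $H$, of the same kind. If they are non-abelian, a \emph{pattern} from $C$ to $C'$ is a pair of markings $(U_i;x_j)$ and $(U_i';x_j')$ with the same $k$ and $l$. If they are abelian, it is an isomorphism $f\colon M\to M'$.

A homomorphism $G\to H$ \emph{follows} the pattern if, after composing with an inner automorphism, it maps $C,V,V_0,N$ into $C',V',V_0',N'$, and the induced map of tops either sends each $U_i$ into $U_i'$ and each $x_j$ to $x_j'$, or equals $f$, respectively.

Each pattern has an evident \emph{inverse}. A pattern from $C$ to itself is \emph{trivial} if its two markings are equal, or if $f=\mathrm{id}$.
\end{definition}

\begin{proposition}\label{Patterns}
One can compute a finite set of patterns from $C$ to $C'$ with the following property. For each isomorphism $\varphi\colon G\to H$ with $\varphi(C)=C'$ there is a twist $\alpha$ at $C'$ such that $\alpha\varphi$ follows one of these patterns and $(\alpha\varphi)^{-1}$ follows its inverse.
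\end{proposition}

\begin{proof}
In the non-abelian case, fix a marking of $C$. Its image under $\varphi$ is a marking of $C'$, so Proposition \ref{Markings}(2) applies.

In the abelian case, $M'$ embeds in the product of the factors $E$ of $V'$ with $C_E=C'$. So Lemma \ref{Linear} gives a finite list containing the restriction $R/V_0\to R'/V_0'$ of every such $\varphi$. The isomorphisms $M\to M'$ with a given restriction form one orbit of the pointwise stabiliser of the direct summand $R'/V_0'$ in $\mathrm{Aut}(M')$. This stabiliser has explicit generators, so we can compute representatives for the orbit modulo $q$. Now apply Lemma \ref{Congruence} to $H$.
\end{proof}

\section{A co-Hopf theorem}\label{CoHopfSection}

This section is devoted to the proof of the following result.

\begin{theorem}\label{CoHopf}
Let $\theta$ be a dense endomorphism of a special group $G$ which follows a trivial pattern at every level. Then $\theta$ is an automorphism.
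\end{theorem}

\subsection{The induction}

We prove for every level $C$ that
\begin{equation}\tag{$*$}
\theta(V)\text{ is conjugate to }V .
\end{equation}
This suffices. Indeed, the factors $D_i$ of $G$ are saturated, and the groups $V_{D_i}$ are normal in $G$. By $(*)$, the injective map $\theta$ sends their product onto itself. This product has finite index, so $\theta$ is onto.

Fix $C$, and assume by induction that $(*)$ holds at all strictly larger levels. After composing with an inner automorphism, $\theta$ maps each of $C,V,V_0,N$ into itself and acts on the top as the pattern prescribes. Let $\varphi=\theta^n$. From now on, \emph{bounded} means bounded independently of $n$.

A \emph{lower product} is a group $L=V_{E_1}\cdots V_{E_p}$, where the $E_i$ are pairwise orthogonal saturated domains with $C_{E_i}\gneq C$. The $V_{E_i}$ commute, being double centralisers of commuting groups, and they lie in $V$. Each $E_i$ is a factor of $V$ or lies in $D$. By Lemma \ref{Cocompact}, applied to $G_D$, there are finitely many $N$-conjugacy classes of lower products.

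\begin{lemma}\label{Lower}
If $L$ is a lower product then $\varphi(L)$ has index at most $\nu^{|\Delta|}$ in $G\cap\pc(\varphi(L))$.
\end{lemma}

\begin{proof}
By induction $\varphi(V_{E_i})$ is conjugate to $V_{E_i}$, so it contains $G_F$ for each of its factors $F$. By Proposition \ref{Standard}(3), factors of commuting groups are equal or orthogonal. So these $F$ are the factors of $\varphi(L)$, and Lemma \ref{Cocompact} applies.
\end{proof}

The factors of $V_0$ give a lower product of finite index in the free abelian group $V_0$. By Lemma \ref{Lower}, $[V_0:\theta^n(V_0)]$ is bounded, so $\theta(V_0)=V_0$. At an abelian level $\theta$ is the identity on $V/V_0$, and $(*)$ follows.

Suppose from now on that the level is non-abelian. Let $(U_i;x_j)$ be the marking, and let $\bar\theta$ and $\bar\varphi$ be the induced endomorphisms of $U$. By Lemma \ref{Injective}, $\varphi^{-1}(C)=C$ and $\varphi^{-1}(N)=N$, so $\bar\varphi$ is injective. We shall prove that $\bar\theta(U_i)=U_i$ for each $i$. Then $\bar\theta$ is an automorphism of $U$. It therefore maps the finite index subgroup $V/V_0$ onto itself, and $(*)$ follows.

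Fix $i$, and let $Y_i\subseteq Y_D$ be a convex subcomplex on which $U_i$ acts cocompactly. Let $u_1,\dots,u_p$ be nontrivial generators of $U_i$. Choose $\Sigma$ to contain lifts of the $u_j$ to $N$, and generators of $C$ and of $N$. Choose $o\in Y_i\cap\Min(\bar\varphi(u_1))$, and geodesics $\gamma_j\subseteq Y_i$ from $o$ to $\bar\varphi(u_j)o$. Our aim is to show that the vertices of the $\gamma_j$ lie in boundedly many $\bar\varphi(U_i)$-orbits.

\subsection{Two lemmas}

Recall that $D=A_\Lambda$. For $v\in\Lambda$, let $G$ act on $T_v$ through $\varphi$, with basepoint $o_v$. Note that $D^\perp$ fixes the image of $D$ in $T_v$ pointwise. Call a segment of $T_v$ \emph{singular} if some $\varphi(G)$-translate of it lies in a side of a relation tripod and has the centre in its interior. The singular segments of any given length lie in boundedly many $\varphi(G)$-orbits.

\begin{lemma}\label{Singular}
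Let $I$ be a nondegenerate segment in the image of some $\gamma_j$ in $T_v$. Suppose that $\varphi(g)$ fixes $I$ pointwise only when $g\in C$. Then $I$ is singular.
\end{lemma}

\begin{proof}
No element of $A$ reverses $I$, since edge stabilisers are root-closed and there are no inversions. So the translates $\varphi(g)I$ correspond to the cosets $gC$, and they can be oriented invariantly. Let $\omega(p,p')$ be the product of the letters $t_{gC}^{\pm1}$ with $\varphi(g)I\subseteq[p,p']$, taken in order and with signs given by orientation. The letters are distinct, so this is a reduced word.

Suppose that $I$ is not singular. Then \eqref{Additive} holds, and we get a section $\sigma$. It is the identity on $C$, since $\varphi(C)$ fixes $o_v$. If $s\in N$ and $\varphi(g)I\subseteq[o_v,\varphi(s)o_v]$, then $\varphi(C)$ fixes $\varphi(g)I$. So $C\le gCg^{-1}$, and $g\in N$. Hence $\sigma$ is a deformation.

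Since $U_i$ is finitely generated and rigid, $\bar\sigma(U_i)$ is conjugate into $U$. So there is a reduced word $y$, in letters indexed by $U$, such that
\[\omega(o_v,\bar\varphi(u)o_v)=y\,(u\cdot y)^{-1}\qquad\text{for }u=u_1^{\pm1},\dots,u_p^{\pm1}.\]
The left side is nontrivial for $u=u_j$, so $y\neq1$. As $U$ permutes these letters freely, the right side is reduced. So the words for $u_1$ and $u_1^{-1}$ begin with the same letter. Then some hyperplane separates $o$ from both $\bar\varphi(u_1)o$ and $\bar\varphi(u_1)^{-1}o$. This contradicts $o\in\Min(\bar\varphi(u_1))$.
\end{proof}

\begin{lemma}\label{Trapped}
Let $1\ne z\in G_D$ satisfy $G\cap\pc(z)^\perp\neq C$. Suppose that $z$ commutes with $\varphi(k)$ for some $k\in G\smallsetminus C$. Then $Z_{G_D}(z)\le\pc(\varphi(L))$ for some lower product $L$.
\end{lemma}

\begin{proof}
Put $B=Z_G(\langle C,k\rangle)\le V$. Since $\varphi(C)\le C$, Proposition \ref{Centralisers} gives
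\begin{equation}\label{InClosure}
z\in G_D\cap Z_G(\varphi(k))\le\cl(\varphi(B)).
\end{equation}

Suppose that $B$ has a factor $F\le D$ with $G\cap F^\perp=C$. Then no other factor of $B$ lies in $D$. Since $k$ centralises $B$ and $k\notin F^\perp$, the group $\pi_F(B)$ is cyclic. So $B$ is abelian, and by \eqref{InClosure} some positive power of $z$ equals $\varphi(b)$ with $b\in B\smallsetminus C$. Every element of $Z_G(b)$ has a power in $\langle\pi_F(b)\rangle\times C$. So $Z_G(b)$ lies in $N$ and has cyclic image in $U$. The same is true of $\varphi(Z_G(b))$ and, by Proposition \ref{Centralisers}, of $Z_G(z)$. This forces $G\cap\pc(z)^\perp$ to have trivial image in $U$, contrary to hypothesis.

So every factor $F$ of $B$ is either a cyclic factor of $V$ or satisfies $G\cap F^\perp\gneq C$. By Lemma \ref{Saturation} the domains $F^+$ define a lower product $L$, and $L$ contains a power of each element of $B$. By \eqref{InClosure},
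\[G_D\cap Z_G(\varphi(k))\le\pc(\varphi(L)).\]
By Lemma \ref{Lower}, some positive power of $z$ equals $\varphi(k')$, and $k'\notin C$. Repeating the argument with $k'$ in place of $k$ proves the lemma.
\end{proof}

\subsection{Counting orbits}

\begin{proposition}\label{Finite}
The groups $\bar\theta^n(U_i)$ lie in finitely many $U_i$-conjugacy classes.
\end{proposition}

\begin{proof}
Consider a geodesic path in $Y_D$ and a label $v$ which occurs on it. The \emph{type} of this pair consists of $v$, the word read along the path, the $G$-orbit of its initial vertex, and the $\varphi(G)$-orbit of its oriented image $I$ in $T_v$. The type is \emph{singular} if $I$ is. Paths of a given length have boundedly many singular types.

Choose integers $1=\ell_0<\ell_1<\dots<\ell_{|\Delta|}$, independent of $n$, so that $\ell_{j+1}/(2|\Delta|\ell_j)$ is an integer larger than $\nu$ and than the number of singular types of length $2|\Delta|\ell_j$.

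Every subpath of one of $\gamma_1,\dots,\gamma_p$ of length $\ell_{|\Delta|}$ contains a \emph{window}. By this we mean a subpath $w$ of some length $\ell_{j+1}$ such that each subpath of $w$ of length $\ell_j$ has the same set of labels $\Theta$ as $w$. Otherwise we would find $|\Delta|+1$ strictly decreasing nonempty sets of labels.

Given a window $w$ and a vertex $x$ on it, let $E=xA_{\Theta'}x^{-1}$ be a factor of $xA_\Theta x^{-1}$, and fix $v\in\Theta'$. Note that $E\le D$ does not depend on $x$. Cut $w$ into \emph{pieces} of length $2|\Delta|\ell_j$.

We claim that the image $I\subseteq T_v$ of a piece has pointwise stabiliser $E^\perp$ in $A$. Certainly $E^\perp$ fixes $I$. Let $v'\in\Theta'$. Since $\Theta'$ does not span a join, the piece crosses a sequence of hyperplanes with labels $v,\dots,v',\dots,v$ in which successive labels are not adjacent in the defining graph. These hyperplanes are nested, so one labelled $v'$ separates two labelled $v$. If $g$ fixes $I$, then it permutes the finitely many hyperplanes separating these two. A power of $g$, and hence $g$ itself, therefore stabilises the one labelled $v'$. The claim now follows from Lemma \ref{Basic}(3).

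In particular, suppose that a piece starting at $x$ has the same type as a piece starting at $x'$. Then
\begin{equation}\label{SameType}
x'=gx\ \text{ with }g\in G_D,\qquad\text{and}\qquad\varphi(k)\in g\,(G\cap E^\perp)\ \text{ for some }k\in G .
\end{equation}
We show that each window contains a vertex from a bounded collection of $\bar\varphi(U)$-orbits.

\smallskip
\emph{Case 1: $G\cap E^\perp=C$.} By Lemma \ref{Singular} the pieces have singular type, so boundedly many types occur. In \eqref{SameType} we have $\varphi(k)\in gC$. So $k\in N$ and $g\in\bar\varphi(U)$. Thus the type of a piece determines the $\bar\varphi(U)$-orbit of its initial vertex.

\smallskip
\emph{Case 2: $G\cap E^\perp\ne C$.} If $\varphi(k)\in E^\perp$ for some $k\notin C$, keep this $k$, and choose two pieces of $w$ whose initial vertices $x$ and $gx$ are in one $G$-orbit. Otherwise all pieces of $w$ have singular type, by Lemma \ref{Singular}. Then two of them have the same type, and we take $x$, $g$ and $k$ from \eqref{SameType}.

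Either way $g\in E\times E^\perp$, the element $\pi_E(g)$ is nontrivial and commutes with $\varphi(k)$, and $k\notin C$. By Lemma \ref{Cocompact} a bounded positive power $z$ of $\pi_E(g)$ lies in $G_D$, and $d(x,zx)$ is bounded. Since $E^\perp\le\pc(z)^\perp$, Lemma \ref{Trapped} gives
\[Z_{G_D}(z)\le Q:=G_D\cap\pc(\varphi(L))\]
for a lower product $L$.

After translating by $\bar\varphi(U)$, we may take $L$ from a finite list independent of $n$. By Lemma \ref{Lower}, $Q\cap\bar\varphi(U)$ has bounded index in $Q$. So it is enough to bound the number of $Q$-orbits of pairs $(z,x)$. By Lemma \ref{Cocompact}, $Q$ acts on a convex subcomplex with at most $\nu$ orbits of vertices. As $\|z\|$ is bounded, $z$ lies in boundedly many $Q$-conjugacy classes. Given $z$, two vertices $x$ with the same $G$-orbit and the same value of $x^{-1}zx$ differ by an element of $Z_{G_D}(z)\le Q$. This completes Case 2.

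\smallskip
Each vertex of each $\gamma_j$ is a bounded distance from $o$ or from a window. So these vertices lie in boundedly many $\bar\varphi(U)$-orbits. They also lie in $Y_i$, which has finitely many $U_i$-orbits of vertices. Normal forms in the free product show that $\bar\varphi(U)\cap U_i=\bar\varphi(U_i)$. As $U$ acts freely, the vertices lie in boundedly many $\bar\varphi(U_i)$-orbits.

The $\bar\varphi(U_i)$-translates of the $\gamma_j$ form a connected graph with boundedly many orbits of vertices. Hence $\bar\varphi(U_i)$ is generated by elements which move $o$ a bounded distance. Since $U_i$ is cocompact on $Y_i$, the proposition follows.
\end{proof}

\subsection{The end of the proof}

By Proposition \ref{Finite} there are $n<n'$ and $g\in U_i$ with $\bar\theta^{n'}(U_i)=g\bar\theta^n(U_i)g^{-1}$. So
\[\beta=\bar\theta^{-n}\circ\ad(g)\circ\bar\theta^n\]
is an injective endomorphism of $U_i$ with image $\bar\theta^{n'-n}(U_i)$. It remains to show that $\beta$ is onto.

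Take the closure in $\widetilde G$ of the preimage of $U_i$ in $N$, and let $W$ be its quotient by the closure of $C$. The map $\pi_D$ induces $W\to\widehat A$, so $U_i$ is a dense subgroup of $W$. By Lemma \ref{Injective}, $\theta$ induces an automorphism of $W$. Hence $\beta$ is the restriction of an inner automorphism of $W$. It follows that $\beta$ fixes the centre of $U_i$ pointwise, and that this centre is the centraliser in $U_i$ of each $\beta^j(U_i)$. By Proposition \ref{Standard}(4), it also follows that $\|\beta(u)\|=\|u\|$ for all $u\in U_i$.

By Lemma \ref{Basic}(4) and projection to $Y_i$, the elements $\beta^j(u_1),\dots,\beta^j(u_p)$ move some vertex of $Y_i$ a distance bounded independently of $j$. So $\beta^{j'}=\ad(h)\circ\beta^j$ for some $j<j'$ and $h\in U_i$. Composing with $\beta$ on the left and on the right gives
\[\ad(\beta(h))\circ\beta^{j+1}=\ad(h)\circ\beta^{j+1}.\]
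So $\beta(h)=hc$ with $c$ central in $U_i$. Then $\|hc^s\|=\|\beta^s(h)\|=\|h\|$ for all $s\ge1$, which forces $c=1$. Therefore $h=\beta^j(h)$ lies in $\beta^j(U_i)$, and $\beta^{j'}(U_i)=\beta^j(U_i)$. Since $\beta$ is injective, it is onto.

This completes the proof of Theorem \ref{CoHopf}. \hfill$\square$

\section{The main theorem and concluding remarks}\label{Conclusion}

\subsection{The algorithms}

\begin{theorem}\label{Main}
There is an algorithm which, given finite presentations of two special groups, decides whether they are isomorphic.
\end{theorem}

\begin{proof}
Realise the groups as special subgroups $G$ and $H$, and compute representatives for the conjugacy classes of their levels. Order the representatives $C_1,\dots,C_s$ for $G$ so that $C_j$ is not conjugate into $C_i$ when $j<i$. A \emph{scheme} is a choice, for each $i$, of a representative level $C_i'$ of $H$ and of one of the patterns from $C_i$ to $C_i'$ given by Proposition \ref{Patterns}. There are finitely many schemes. For each one, ask whether there are
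\begin{itemize}
\item a dense homomorphism $\varphi\colon G\to H$ following all of its patterns, and
\item a dense homomorphism $\psi\colon H\to G$ following all of their inverses.
\end{itemize}
Theorem \ref{DM} answers these questions. The unknowns are the images of generators and one conjugating element for each level. Apart from the defining relations, each condition says that some word in the unknowns lies in a coset of a special subgroup, or in a product $U_j'\times D'^\perp$. Here $U_j'$ is special by Proposition \ref{Markings}(1). Density is a finite disjunction of systems of such conditions. We claim that $G\cong H$ exactly when the answer is yes for some scheme.

Suppose that $\varphi$ and $\psi$ exist. Then $\psi\varphi$ is dense and follows a trivial pattern at every level. By Theorem \ref{CoHopf} it is an automorphism, so $\psi$ is onto. Also $\varphi\psi$ is dense, so $\psi$ is injective by Lemma \ref{Injective}.

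Conversely, let $\varphi$ be an isomorphism. We modify it for $i=1,\dots,s$ in turn. By Lemma \ref{Canonical}, after composing with an inner automorphism, $\varphi(C_i)$ is a representative level $C_i'$. Compose with the twist at $C_i'$ given by Proposition \ref{Patterns}. By Lemma \ref{Independent}, $\varphi$ and $\varphi^{-1}$ still follow the patterns and inverse patterns obtained for $j<i$. Isomorphisms are dense, so at the end $\varphi$ and $\varphi^{-1}$ are as required.
\end{proof}

\begin{theorem}\label{Marked}
There is an algorithm which, given finite presentations of special groups $G$ and $H$ and finite tuples $\mathbf g_1,\dots,\mathbf g_p$ in $G$ and $\mathbf h_1,\dots,\mathbf h_p$ in $H$, decides whether some isomorphism $G\to H$ takes each $\mathbf g_j$ to a conjugate of $\mathbf h_j$.
\end{theorem}

\begin{proof}
Require of deformations and weak deformations that each $\sigma(\langle\mathbf g_j\rangle)$ be elliptic, and likewise for $H$. This condition can be written as equations with regular constraints. It is preserved by the constructions in Lemmas \ref{Combine}, \ref{Decide} and \ref{Extend}, and by the last of these every twist is now a conjugation on each tuple.

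In Lemma \ref{Linear}, Proposition \ref{Patterns} and the proof of Theorem \ref{Main}, consider only homomorphisms which match the tuples up to conjugacy. In Theorem \ref{CoHopf}, assume that $\theta$ is a conjugation on each $\mathbf g_j$. The only point to check is that the sections built in Lemmas \ref{Linear} and \ref{Singular} satisfy the new requirement.

Include the entries of the $\mathbf g_j$ in $\Sigma$. In both lemmas there are vertices $o_j$ of the tree, and a computable $d_0$ independent of $\varphi$, with $d(o_j,\varphi(s)o_j)\le d_0$ for every entry $s$ of $\mathbf g_j$. Writing $o$ for the basepoint of the tree, add to the relation tripods those spanned by $o,o_j,\varphi(s)o_j$ and by $o,\varphi(s)o_j,\varphi(s)o$. In Lemma \ref{Linear}, increase $b$ so that $b\ge d_0$. In Lemma \ref{Singular}, also call a segment singular if it has a translate in some $[o_j,\varphi(s)o_j]$; this adds boundedly many orbits. In both cases $\omega(o_j,\varphi(s)o_j)=1$, and so $\sigma(s)=\omega(o,o_j)\,s\,\omega(o,o_j)^{-1}$. Thus $\sigma(\langle\mathbf g_j\rangle)$ is elliptic.
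\end{proof}

\subsection{Conclusions}

Special cube complexes are aspherical. Bartels and L\"uck \cite{BL} proved that closed aspherical manifolds of dimension at least five with isomorphic CAT$(0)$ fundamental groups are homeomorphic. So Theorem \ref{Main} has the following consequence.

\begin{corollary}
It is decidable whether two compact special cube complexes are homotopy equivalent. It is decidable whether two triangulated closed aspherical manifolds of dimension at least five with special fundamental groups are homeomorphic.
\end{corollary}

Several steps of the algorithm proceed by enumeration, and we have not estimated its running time. Nor have we treated groups which are only virtually special. For these one would need, at least, a version of Theorem \ref{DM} for equations twisted by a finite group of outer automorphisms.

Our proof relies on residual finiteness and on the solvability of equations. It says nothing about the isomorphism problem for general cocompactly cubulated groups, or for general CAT$(0)$ groups.

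\begin{thebibliography}{99}

\bibitem{AM} Y. Antol\'in, A. Minasyan, \emph{Tits alternatives for graph products}, J. Reine Angew. Math. 704 (2015) 55--83.

\bibitem{BL} A. Bartels, W. L\"uck, \emph{The Borel conjecture for hyperbolic and CAT$(0)$-groups}, Ann. of Math. 175 (2012) 631--689.

\bibitem{Bridson} M. R. Bridson, \emph{On the subgroups of right-angled Artin groups and mapping class groups}, Math. Res. Lett. 20 (2013) 203--212.

\bibitem{DGr} F. Dahmani, D. Groves, \emph{The isomorphism problem for toral relatively hyperbolic groups}, Publ. Math. IH\'ES 107 (2008) 211--290.

\bibitem{DGu} F. Dahmani, V. Guirardel, \emph{The isomorphism problem for all hyperbolic groups}, Geom. Funct. Anal. 21 (2011) 223--300.

\bibitem{DT} F. Dahmani, N. Touikan, \emph{Deciding isomorphy using Dehn fillings, the splitting case}, Invent. Math. 215 (2019) 81--169.

\bibitem{Day} M. B. Day, \emph{Full-featured peak reduction in right-angled Artin groups}, Algebr. Geom. Topol. 14 (2014) 1677--1743.

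\bibitem{Delzant} T. Delzant, \emph{L'image d'un groupe dans un groupe hyperbolique}, Comment. Math. Helv. 70 (1995) 267--284.

\bibitem{DM} V. Diekert, A. Muscholl, \emph{Solvability of equations in graph groups is decidable}, Internat. J. Algebra Comput. 16 (2006) 1047--1069.

\bibitem{Droms} C. Droms, \emph{Isomorphisms of graph groups}, Proc. Amer. Math. Soc. 100 (1987) 407--408.

\bibitem{EH} A. Escalier, C. Horbez, \emph{Isomorphisms and automorphisms of graph products of groups}, arXiv:2607.22303.

\bibitem{F1} E. Fioravanti, \emph{On automorphisms and splittings of special groups}, Compos. Math. 159 (2023) 232--305.

\bibitem{F2} E. Fioravanti, \emph{Generators for automorphisms of special groups}, arXiv:2601.22789.

\bibitem{F3} E. Fioravanti, \emph{The Twist Conjecture and the Isomorphism Problem for Coxeter groups}, arXiv:2608.28348.

\bibitem{FR} D. I. Fouxe-Rabinovitch, \emph{\"Uber die Automorphismengruppen der freien Produkte I, II}, Mat. Sbornik 8 (1940) 265--276; 9 (1941) 183--220.

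\bibitem{Groves} D. Groves, \emph{Limits of (certain) CAT$(0)$ groups, I: Compactification}, Algebr. Geom. Topol. 5 (2005) 1325--1364.

\bibitem{Haglund} F. Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata 135 (2008) 167--209.

\bibitem{HW} F. Haglund, D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008) 1551--1620.

\bibitem{KP} A. Ko\'scielski, L. Pacholski, \emph{Complexity of Makanin's algorithm}, J. ACM 43 (1996) 670--684.

\bibitem{Minasyan} A. Minasyan, \emph{Hereditary conjugacy separability of right angled Artin groups and its applications}, Groups Geom. Dyn. 6 (2012) 335--388.

\bibitem{MO} A. Minasyan, D. Osin, \emph{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. 362 (2015) 1055--1105.

\bibitem{SelaIso} Z. Sela, \emph{The isomorphism problem for hyperbolic groups I}, Ann. of Math. 141 (1995) 217--283.

\bibitem{SelaGAFA} Z. Sela, \emph{Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank 1 Lie groups II}, Geom. Funct. Anal. 7 (1997) 561--593.

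\bibitem{Servatius} H. Servatius, \emph{Automorphisms of graph groups}, J. Algebra 126 (1989) 34--60.

\bibitem{Stallings} J. Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965) 170--181.

\bibitem{Toinet} E. Toinet, \emph{Conjugacy $p$-separability of right-angled Artin groups and applications}, Groups Geom. Dyn. 7 (2013) 751--790.

\end{thebibliography}

\end{document}
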